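\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title[Conformal nets from unitary VOSAs]{Conformal nets from unitary vertex operator superalgebras}
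\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every simple unitary vertex operator superalgebra is strongly graded-local and therefore generates an irreducible graded-local conformal net. Neither rationality nor finite generation nor any energy bound is assumed. In the purely even case this is the strong locality conjecture of Carpi, Kawahigashi, Longo and Weiner. We also prove that every unitary module integrates to a representation of the net. As an application, a unitary minimal $W$-algebra is strongly rational exactly when its net is completely rational, as conjectured by Carpi and Gaudio.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A unitary chiral conformal field theory can be described by its fields or by its bounded local observables. The first description leads to unitary vertex operator algebras (VOAs) and the second to conformal nets on $S^1$. When fermions are present, one uses vertex operator superalgebras (VOSAs) and graded-local conformal nets. Two analytic problems arise in passing from fields to observables. The vertex operators have to be controlled by powers of the energy, and their algebraic commutation relations have to be promoted to commutation of von Neumann algebras.

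Carpi, Kawahigashi, Longo and Weiner \cite{CKLW18} called a unitary VOA \emph{strongly local} when both problems have a positive answer. They conjectured that every simple unitary VOA is strongly local \cite[Conjecture 8.18]{CKLW18}. The corresponding notion for VOSAs, \emph{strong graded locality}, is due to Carpi, Gaudio and Hillier \cite{CGH}.

The property has been established for several classes of models. Carpi and Gaudio \cite[Theorem 3.6]{CG} proved it for the unitary minimal $W$-algebras by showing that their generators obey linear energy bounds. Such bounds fail for fields of weight $d>2$. Carpi, Tanimoto and Weiner \cite{CTW22} showed that bounds of order $d-1$ can replace them, and treated the unitary $W_3$-algebras. Carpi and Tomassini \cite{CT23} obtained polynomial energy bounds under $C_2$-cofiniteness, and the recent preprint \cite{OAI26} proves strong locality for strongly rational unitary VOAs. In the opposite direction, Henriques and Tener \cite{HT25,HT26a,HT26b} proved that every conformal net comes from a strongly local VOA. In \cite{HT26b} they give a list of conditions equivalent to strong locality, and leave as a conjecture that all unitary VOAs satisfy them.

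Here we prove that \emph{every simple unitary VOSA is strongly graded-local} (Theorem \ref{theo:main}). Combined with the work of Henriques and Tener, this gives a bijection between simple unitary VOAs and irreducible conformal nets. The main step is the estimate
\begin{equation}\label{eq:intro}
\norm{e^{-sL_0}Y(a,1)e^{-sL_0}}\leq A\,(K/s)^{d}\,\norm{a},
\qquad a\in V_d,\quad 0<s\leq 1,
\end{equation}
which holds on every unitary module, with constants depending only on $V$ (Theorem \ref{theo:scaling}). It also implies that every unitary module integrates to a representation of the net (Theorem \ref{theo:modules}). From this we deduce \cite[Conjecture 4.11]{CG} on the complete rationality of the nets of minimal $W$-algebras (Theorem \ref{theo:W}).

The idea behind \eqref{eq:intro} is as follows. We use a flow of univalent maps of the unit disc which has a repelling fixed point at $1$ and moves the rest of the circle slowly. It compares $Y(a,1)\psi$ with a vector whose squared norm is a four-point function in which two insertions are very close. In the operator product expansion of these insertions, high weights are strongly suppressed. This gives inequalities that improve themselves. A first application bounds all structure constants of $V$ exponentially in the weights, and a second one gives \eqref{eq:intro}.

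Several ingredients come from earlier work. Bounding structure constants through crossing symmetry and positivity is the basic idea of the conformal bootstrap; see \cite{Adv25} for its use in a commutative reconstruction problem. Quantum energy inequalities \cite{FH05} were used to control non-unitary Virasoro flows in \cite{HTann}. The positivity of normally ordered squares, and the passage from exponential to polynomial bounds by a contraction, appear in \cite{CT23} and \cite{OAI26}, where $C_2$-cofiniteness is the starting point. Our derivation of local bounds from global ones adapts the method of \cite{CTW22}. Creation operators are used to integrate modules in the strongly rational case in \cite{OAI26}, following \cite{Gui19,Ten24}.

Section \ref{sec:prelim} fixes the notation and lists the known results that we need. Section \ref{sec:locality} contains the proofs of \eqref{eq:intro} and of strong graded locality. Section \ref{sec:reps} treats modules and minimal $W$-algebras.

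\section{Preliminaries}\label{sec:prelim}

Our terminology is that of \cite{CGH} and \cite[Section 2]{CG}. Throughout, $V$ is a simple unitary VOSA with vacuum $\Omega$, conformal vector $\nu$ and central charge $c\geq0$. Thus $V=\bigoplus_{d\in\frac12\Z_{\geq0}}V_d$, each $V_d$ is finite-dimensional and has parity $2d$ mod $2$, and $V_0=\C\Omega$. For $a\in V_d$ we write
\[
Y(a,z)=\sum_{n\in\Z}a_{(n)}z^{-n-1}=\sum_{n\in\Z-d}a_nz^{-n-d},
\]
and we extend $a\mapsto a_n$ linearly. Scalar products are linear in the second variable. If $\theta$ is the antiunitary PCT operator, then $\overline a:=e^{L_1}(-1)^{2L_0^2+L_0}\theta(a)$ defines an antilinear involution of $V$.

\begin{defin}
A \emph{unitary module} is an untwisted $V$-module $M=\bigoplus_\ell M_\ell$, graded by the eigenvalues of $L_0$, such that $M_{\leq E}:=\bigoplus_{\ell\leq E}M_\ell$ is finite-dimensional for every $E$, together with a scalar product satisfying $(a_n\phi|\psi)=(\phi|\overline a_{-n}\psi)$.
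\end{defin}

A unitary module is an orthogonal sum of irreducible ones. The weights of an irreducible one lie in $\Delta+\frac12\Z_{\geq0}$, where $\Delta\geq0$ is the lowest weight. In particular, at most $2E+1$ of them are $\leq E$. The VOSA $V$ is itself an irreducible unitary module.

We use the following standard identities \cite{FHL93,Kac01,LL04}. Here $a\in V_k$, the vector $b$ has definite parity, brackets are graded commutators, and the signs $\pm$ will play no role.
\begin{align}
[a_m,b_n]&=\sum_{j\geq0}\binom{m+k-1}{j}(a_{(j)}b)_{m+n}
&&(m\in\Z-k),\label{eq:comm}\\
(a_{(j)}b)_0&=\sum_{i=0}^j(-1)^{j-i}\binom ji[a_{i-k+1},b_{k-1-i}]
&&(j\geq0),\label{eq:inv}\\
(a_{(-1)}b)_0&=\sum_{m\leq-k}a_mb_{-m}+\sum_{m>-k}b_{-m}a_m
&&(a\text{ even}),\label{eq:normal}\\
a_{(n)}b&=\pm\sum_{i\geq0}\frac{(-1)^i}{i!}L_{-1}^i\,b_{(n+i)}a.\label{eq:skew}
\end{align}
Moreover, for $\phi,\psi\in M$ and $0<q<1$,
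\begin{equation}\label{eq:ope}
(\phi|Y(b,1)Y(a,q)\psi)=\pm\sum_{j\in\Z}(q-1)^{-j-1}(\phi|Y(a_{(j)}b,1)\psi).
\end{equation}
Indeed, the two sides are the Laurent expansions at $0$ and at $1$ of a rational function of $q$ with no other finite poles.

For $\xi=(\xi_\ell)\in\prod_\ell M_\ell$ and $s\in\R$ we put
\[
\norm{\xi}_s^2:=\sum_\ell e^{2s\ell}\norm{\xi_\ell}^2 .
\]
We regard $Y(a,1)\psi=\sum_na_n\psi$ as an element of $\prod_\ell M_\ell$. For homogeneous $a,\psi$ and large $n$ we have $\norm{a_{-n}\psi}^2=\pm(\psi|[a_{-n},\overline a_n]\psi)$. By \eqref{eq:comm}, the components of $Y(a,1)\psi$ therefore grow at most polynomially in norm. Hence $\norm{Y(a,1)\psi}_{-\eps}<\infty$ for all $\eps>0$.

Let $\Hil_M$ be the completion of $M$, and let $\Hil_M^\infty$ be the Fr\'echet space of smooth vectors for $L_0$. We recall some facts valid in every unitary positive-energy representation of the Virasoro algebra; see \cite{GW85,Tol99} and \cite[Section 3.2]{CKLW18}. First,
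\begin{equation}\label{eq:linear}
\norm{L_n\psi}\leq C(1+|n|)^{3/2}\norm{(1+L_0)\psi},
\end{equation}
with $C$ depending only on $c$. For another such constant it follows that
\begin{equation}\label{eq:bar}
\sum_{i\geq0}\frac1{i!}\norm{L_1^ia}\leq C^k\norm a\qquad(a\in V_k).
\end{equation}
The left side is also the sum of the norms of the homogeneous components of $\overline a\in V_{\leq k}$.

Next, identify $S^1$ with $\R/2\pi\Z$. For real $u\in C^\infty(S^1)$ the operator $T(u):=\sum_n\widehat u_nL_n$ is essentially self-adjoint on $\Hil_M^\infty$. There is a projective unitary representation $U$ of the universal cover $\Diff^+(S^1)^{(\infty)}$ with $U(\exp tu)=e^{itT(u)}$ up to a phase. This group acts on $\R$ and is generated by exponentials; see the proof of \cite[Proposition 4.8]{CG}. For $\psi\in\Hil_M^\infty$, the map $t\mapsto e^{itT(u)}\psi$ is smooth with values in $\Hil_M^\infty$.

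Finally, let $u>0$, let $\lambda:=2\pi/\int_{S^1}u^{-1}$ be its harmonic mean, and choose $\gamma\in\Diff^+(S^1)^{(\infty)}$ with $\gamma'=\lambda/u$. The transformation law of the stress-energy tensor \cite{FH05} gives
\begin{equation}\label{eq:straighten}
U(\gamma)T(u)U(\gamma)^*=\lambda L_0+\frac c{24}(\widehat u_0-\lambda)-\frac c{48\pi}\int_{S^1}\frac{u'^2}u .
\end{equation}
Note that $\widehat u_0\geq\lambda$. Suppose now that $u\in C^\infty(S^1)$ equals $w^2$ for a real $w\in C^1([-\pi,\pi])$. Applying \eqref{eq:straighten} to $u+\eta$ and letting $\eta\downarrow0$ gives the quantum energy inequality of \cite{FH05},
\begin{equation}\label{eq:qei}
T(w^2)\geq-\frac c{12\pi}\int_{-\pi}^\pi w'^2 .
\end{equation}

The VOSA $V$ is \emph{energy-bounded} if each $a\in V$ satisfies an estimate $\norm{a_nb}\leq C_a(1+|n|)^p\norm{(1+L_0)^pb}$ for some $p$. In that case the smeared vertex operator $Y(a,f)$ is the closure of $\sum_n\widehat f_na_n$, where $f$ is a smooth periodic or antiperiodic function according to the parity of $a$. It has $\Hil_V^\infty$ as a core, and both it and its adjoint act continuously on $\Hil_V^\infty$. On this space, smeared vertex operators with disjoint supports commute in the graded sense. The same applies to energy-bounded modules.

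For a closed operator $G$, we denote by $W^*(G)$ the commutant of the set of bounded $x$ with $xG\subseteq Gx$ and $x^*G\subseteq Gx^*$. For an open interval $I\subset S^1$, the von Neumann algebra $\A_V(I)$ is generated by all $W^*(Y(a,f))$ with $\supp f\subset I$. Restricting $a$ to a subset $\mathfrak F$ defines $\A_{\mathfrak F}(I)$. Let $I'$ be the complementary interval, $\Gamma$ the parity operator, and $Z:=(1-i\Gamma)/(1-i)$. One calls $V$ \emph{strongly graded-local} if it is energy-bounded and $\A_V(I')\subseteq Z\A_V(I)'Z^*$ for all $I$. Then $\A_V$ is an irreducible graded-local conformal net \cite[Section 4]{CGH}.

\begin{theo}[{\cite[Theorem 6.4]{CGH}, \cite[Theorem 8.1]{CKLW18}}]\label{theo:generators}
Suppose that $V$ is energy-bounded and generated by a set $\mathfrak F$ of quasi-primary vectors. If $\A_{\mathfrak F}(I')\subseteq Z\A_{\mathfrak F}(I)'Z^*$ for all $I$, then $V$ is strongly graded-local.
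\end{theo}

\section{Strong graded locality}\label{sec:locality}

In Subsections \ref{sub:deform}--\ref{sub:scaling}, $M$ is an irreducible unitary module. The letter $C$ denotes a constant $\geq1$ which depends only on $c$ and may change from one occurrence to the next.

\subsection{A deformation inequality}\label{sub:deform}

For $\eps>0$ and $s,E\geq0$, define
\[
N_E(d;\eps,s):=\sup\bigl\{\norm{Y(a,1)\psi}_{-\eps}\ :\ a\in V_d,\ \psi\in M_{\leq E},\ \norm a\leq1,\ \norm\psi_s\leq1\bigr\}.
\]
This number is finite and non-increasing in $\eps$.

\begin{prop}\label{prop:deform}
There is $C_0\geq1$, depending only on $c$, with the following property. Let $0<\sigma\leq\frac12$ and $s,t,E\geq0$, and put $\eps:=\sigma e^{-t}/4$. Then for all $d$,
\begin{equation}\label{eq:deform}
N_E(d;\sigma/2,s+2\sigma t)\leq e^{ct}\,(C_0/\sigma)^d\max_{0\leq k\leq d}\eps^kN_E(k;\eps,s).
\end{equation}
\end{prop}

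The useful feature is that $\eps$ decreases exponentially in $t$, while the loss in $s$ is only linear in $t$.

\begin{proof}
Put $\rho:=1-\sigma$ and
\[
X:=\sigma L_0-\sigma^2\sum_{j\geq1}\rho^{j-1}L_j,
\qquad
H:=L_0+\sum_{j\geq1}\rho^{j-1}\sigma^{-j}L_j .
\]
The operator $X$ preserves the finite-dimensional space $M_{\leq E}$, and $H$ preserves $V_{\leq d}$. By \eqref{eq:linear}, $X$ also acts on the elements of $\prod_\ell M_\ell$ of polynomial growth.

\smallskip
\emph{Step 1: a commutation relation.} Under the correspondence $L_j\leftrightarrow z^{j+1}\partial_z$, the operator $X$ corresponds to $v(z)\partial_z$, where
\[
v(z)=\frac{\sigma z(1-z)}{1-\rho z},
\qquad
v(1+y)=-y-\sum_{j\geq1}\rho^{j-1}\sigma^{-j}y^{j+1}.
\]
We have $[L_j,Y(b,1)]=\sum_{i\geq-1}\binom{j+1}{i+1}Y(L_ib,1)$. Summing over $j$ with the coefficients of $X$ produces the Taylor coefficients of $v$ at $1$. Hence
\begin{equation}\label{eq:XH}
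XY(b,1)\phi=Y(b,1)X\phi-Y(Hb,1)\phi\qquad(b\in V,\ \phi\in M).
\end{equation}

\smallskip
\emph{Step 2: bounds for the real part of $X$.} For $0<r<1$, let $P_r(x)=\sum_nr^{|n|}e^{inx}$ be the Poisson kernel. We can write
\[
P_r=\frac{1+r}{1-r}\cos^2\alpha,\qquad
\frac{1+r}{1-r}-P_r=\frac{1+r}{1-r}\sin^2\alpha,
\]
where $\alpha(x)=\arctan\bigl(\frac{2\sqrt r}{1-r}\sin\frac x2\bigr)$. On $[-\pi,\pi]$ we have $0\leq\alpha'\leq(1-r)^{-1}$ and $\int\alpha'\leq\pi$. Thus $\int\alpha'^2\leq\pi/(1-r)$, and \eqref{eq:qei} gives
\begin{equation}\label{eq:poisson}
-\frac c{6(1-r)^2}\leq T(P_r)\leq\frac{1+r}{1-r}L_0+\frac c{6(1-r)^2}.
\end{equation}
For real $p$ with $r:=\rho e^{-p}<1$, put
\[
X_p:=e^{pL_0}Xe^{-pL_0}=\sigma L_0-\frac{\sigma^2}\rho\sum_{j\geq1}r^jL_j .
\]
As quadratic forms on $\Hil_M^\infty$, we have $\re X_p=\sigma L_0-\frac{\sigma^2}{2\rho}(T(P_r)-L_0)$. If $p\geq0$, then $1-r\geq\sigma$, and \eqref{eq:poisson} yields
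\begin{equation}\label{eq:upper}
\re X_p\leq2\sigma L_0+c/6 .
\end{equation}
If $p=-\delta$ with $0<\delta\leq\sigma/2$, then $1-r\geq e^{-\delta}-\rho\geq\sigma-\delta\geq\sigma/2$. Since $\frac r{\rho(1-r)}=(e^{-\delta}-\rho)^{-1}$, \eqref{eq:poisson} yields
\begin{equation}\label{eq:lower}
\re X_{-\delta}\geq\Bigl(\sigma-\frac{\sigma^2}{\sigma-\delta}\Bigr)L_0-\frac{2c}3
=-\frac{\sigma\delta}{\sigma-\delta}L_0-\frac{2c}3 .
\end{equation}

\smallskip
\emph{Step 3: two differential inequalities.} Let $a\in V_d$ and $\psi\in M_{\leq E}$. For $0\leq\tau\leq t$, put $p(\tau):=s+2\sigma(t-\tau)$ and $\zeta(\tau):=e^{p(\tau)L_0}e^{\tau X}\psi$. Then $\zeta'=(X_{p(\tau)}-2\sigma L_0)\zeta$. By \eqref{eq:upper} and Gronwall's inequality,
\begin{equation}\label{eq:in}
\norm{e^{tX}\psi}_s\leq e^{ct/6}\norm\psi_{s+2\sigma t}.
\end{equation}
Next put $\xi(\tau):=Y(e^{(\tau-t)H}a,1)e^{(t-\tau)X}\psi$. This is a smooth curve in a finite-dimensional space of elements of polynomial growth, and $\xi'=-X\xi$ by \eqref{eq:XH}. Let $\delta:[0,t]\to(0,\sigma/2]$ be the solution of
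\[
\delta'=\frac{\sigma\delta}{\sigma-\delta},\qquad\delta(t)=\sigma/2 .
\]
The function $\log\delta-\delta/\sigma-\tau$ is constant, so $\delta(0)\geq\frac\sigma2e^{-1/2-t}\geq\eps$. The smooth vectors $\widetilde\zeta(\tau):=e^{-\delta(\tau)L_0}\xi(\tau)$ satisfy $\widetilde\zeta'=-(\delta'L_0+X_{-\delta})\widetilde\zeta$. By \eqref{eq:lower} we get $\norm{\widetilde\zeta(t)}\leq e^{2ct/3}\norm{\widetilde\zeta(0)}$, and therefore
\begin{equation}\label{eq:out}
\norm{Y(a,1)\psi}_{-\sigma/2}\leq e^{2ct/3}\norm{Y(e^{-tH}a,1)e^{tX}\psi}_{-\eps}.
\end{equation}

\smallskip
\emph{Step 4: the components of $e^{-tH}a$.} Let $a^k\in V_k$ be these components, where $d-k\in\Z_{\geq0}$. We have $a^d=e^{-td}a$. For $k<d$, expand $e^{-tH}$ in its finite Dyson series around $e^{-tL_0}$. Then $a^k$ is a sum over at most $2^{d-k}$ chains of weights $d=d_0>d_1>\dots>d_m=k$. The time integral attached to such a chain is
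\[
\int_{\substack{t_0+\dots+t_m=t\\ t_i\geq0}}e^{-\sum_it_id_i}\,dt_0\cdots dt_{m-1}
\leq e^{-tk}\prod_{i<m}\frac1{d_i-k}\leq\frac{e^{-tk}}{m!}.
\]
Here $d\geq1$, so by \eqref{eq:linear} the norm of $L_j$ on $V_{\leq d}$ is at most $C^jd$ for $j\geq1$. The product of operators attached to the chain thus has norm at most $d^m(C/\sigma)^{d-k}$. As $d^m/m!\leq e^d$, we obtain for all $k$
\[
\norm{a^k}\leq C^d\sigma^{k-d}e^{-tk}\norm a=(C/\sigma)^d(4\eps)^k\norm a .
\]
There are at most $d+1\leq e^d$ components. Inserting this estimate and \eqref{eq:in} in \eqref{eq:out} proves \eqref{eq:deform}.
\end{proof}

\subsection{Exponential bounds}\label{sub:exp}

For $0\leq d\leq D$ and $h\geq0$, define
\begin{align*}
S_M(d,D)&:=\max\bigl(1,\ \sup\{\norm{a_n\psi}\ :\ a\in V_{\leq d},\ \psi\in M_{\leq D},\ n\geq-D\}\bigr),\\
R(d,h)&:=\sup\{\norm{a_nb}\ :\ a,b\in V_{\leq d},\ a_nb\in V_{\leq h}\},
\end{align*}
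where $a,b,\psi$ range over homogeneous unit vectors. Both quantities are finite, at least $1$, and non-decreasing in each argument. The next lemma controls structure constants by those in which one of the weights is at most $D/2$.

\begin{lem}\label{lem:halve}
If $D\geq D_0:=\max(1,16c)$ and $0\leq d\leq D$, then
\[
S_M(d,D)^2\leq C^D\,R(d,D/2)\,S_M(D/2,D).
\]
\end{lem}

\begin{proof}
Write $S:=S_M(d,D)$ and $\Theta:=R(d,D/2)S_M(D/2,D)$. Since $D\geq1$, polynomials in $D$ can be absorbed in $C^D$. Take unit vectors $a\in V_k$ and $\psi\in M_\ell$, with $0<k\leq d$ and $\ell\leq D$. For integers $0\leq h\leq2k$, put
\[
q_h:=\bigl(\psi\,\big|\,(a_{(2k-1-h)}\overline a)_0\psi\bigr),
\]
except that $q_{2k}:=0$ if $a$ is odd.

We need two bounds for these numbers. The vector $a_{(2k-1-h)}\overline a$ belongs to $V_{\leq h}$, so \eqref{eq:bar} gives
\begin{equation}\label{eq:qlow}
|q_h|\leq C^D\Theta\qquad(h\leq D/2).
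\end{equation}
On the other hand, \eqref{eq:inv} and \eqref{eq:normal} express each $q_h$ as a linear combination of the numbers $\norm{a_m\psi}^2$ and $\norm{\overline a_m\psi}^2$ with $|m|\leq D$. The absolute values of the coefficients sum to at most $C^D$. Hence, by \eqref{eq:bar} again,
\begin{equation}\label{eq:qall}
|q_h|\leq C^DS^2\qquad(0\leq h\leq2k).
\end{equation}

Conversely, the $q_h$ control all modes of $a$ on $\psi$. For $m\in\Z-k$, \eqref{eq:comm} gives
\[
\kappa_m:=\norm{\overline a_{-m}\psi}^2-(-1)^{2k}\norm{a_m\psi}^2
=\sum_{h=0}^{2k-1}\binom{m+k-1}{2k-1-h}q_h .
\]
If $a$ is odd, then $\norm{a_m\psi}^2\leq\kappa_m$. If $a$ is even, then \eqref{eq:normal} writes $q_{2k}$ as a sum of squared norms, among which is either $\norm{a_m\psi}^2$ or $\norm{\overline a_{-m}\psi}^2$. In both cases $\norm{a_m\psi}^2\leq|\kappa_m|+q_{2k}$. It follows that
\[
\sum_{|m|\leq D}\norm{a_m\psi}^2\leq C^D\sum_{h=0}^{2k}|q_h| .
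\]
For $m>D$ we have $a_m\psi=0$. For $m<-D$ we have $\overline a_{-m}\psi=0$, so $\norm{a_m\psi}^2=|\kappa_m|$. In this last range write $m=-k-i$ with $i\geq1$. The weight of $a_m\psi$ is at least $i$, and for $0<\eps\leq\frac12$ and $j\geq0$,
\[
\sum_{i\geq0}e^{-2\eps i}\left|\binom{-i-1}j\right|=(1-e^{-2\eps})^{-j-1}\leq\eps^{-j-1}.
\]
Adding the contributions and using \eqref{eq:qlow} and \eqref{eq:qall}, we find
\[
\eps^{2k}\norm{Y(a,1)\psi}_{-\eps}^2\leq C^D\sum_{h=0}^{2k}\eps^h|q_h|\leq C^D\bigl(\Theta+\eps^{D/2}S^2\bigr).
\]
A vector of $M_{\leq D}$ has at most $2D+1$ homogeneous components. Therefore
\begin{equation}\label{eq:Nsmall}
\eps^{2k}N_D(k;\eps,0)^2\leq C^D\bigl(\Theta+\eps^{D/2}S^2\bigr)\qquad(0\leq k\leq d),
\end{equation}
the case $k=0$ being clear from $V_0=\C\Omega$.

Now fix $\sigma:=1/32$ and let $t\geq0$. For $a,\psi$ as above and $n\geq-D$, the weight of $a_n\psi$ is at most $2D$. Hence
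\[
\norm{a_n\psi}\leq e^{\sigma D}\norm{Y(a,1)\psi}_{-\sigma/2}\leq e^{\sigma D+2\sigma tD}N_D(k;\sigma/2,2\sigma t).
\]
Apply Proposition \ref{prop:deform} with $s=0$, and then \eqref{eq:Nsmall}. For a constant $C_1\geq1$ depending only on $c$, we get
\[
S^2\leq C_1^De^{2ct+tD/8}\bigl(\Theta+e^{-tD/2}S^2\bigr)
\leq(C_1e^{t/4})^D\,\Theta+(C_1e^{-t/4})^DS^2,
\]
where the second inequality uses $D\geq16c$. Choose $t$ with $C_1e^{-t/4}=\frac12$. The last term is then at most $S^2/2$ and can be moved to the left side.
\end{proof}

\begin{prop}\label{prop:exp}
There is $K_0\geq1$, depending only on $V$, such that
\[
\norm{a_n\psi}\leq K_0^{\,d+\ell+\ell'}\norm a\norm\psi
\]
whenever $a\in V_d$, $\psi\in M_\ell$ and $\ell':=\ell-n\geq0$.
\end{prop}

\begin{proof}
Put $S(D):=S_V(D,D)$, and let $D\geq D_0$. By definition, $R(D/2,D/2)\leq S(D/2)$. So Lemma \ref{lem:halve} with $d=D/2$ gives
\begin{equation}\label{eq:mixed}
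S_M(D/2,D)\leq C^DS(D/2).
\end{equation}
We claim that also
\begin{equation}\label{eq:RS}
R(D,D/2)\leq C^DS_V(D/2,D).
\end{equation}
Let $a,b\in V_{\leq D}$ and $v\in V_{\leq D/2}$ be homogeneous unit vectors. We have $(v|a_nb)=(\overline a_{-n}v|b)$. For a homogeneous component $x$ of $\overline a$ and $p\in\Z$, \eqref{eq:skew} gives
\[
|(x_{(p)}v|b)|\leq\sum_{i\geq0}\frac1{i!}\bigl|(v_{(p+i)}x|L_1^ib)\bigr|
\leq S_V(D/2,D)\norm x\sum_{i\geq0}\frac1{i!}\norm{L_1^ib}.
\]
Two applications of \eqref{eq:bar} prove \eqref{eq:RS}.

Now use Lemma \ref{lem:halve} with $d=D$, together with \eqref{eq:RS} and with \eqref{eq:mixed} for both $V$ and $M$. The result is
\begin{equation}\label{eq:recursion}
S_M(D,D)\leq C^DS(D/2)\qquad(D\geq D_0).
\end{equation}
Iterating \eqref{eq:recursion} with $M=V$ gives $S(D)\leq C^{2D}S(D_0)$ for all $D\geq0$. By \eqref{eq:recursion} and monotonicity, there is then $K_1$, depending only on $V$, with $S_M(D,D)\leq K_1^D$ for all $D\geq1$. For $d\geq\frac12$ the proposition follows by taking $D=2(d+\ell+\ell')$. For $d=0$ it is trivial.
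\end{proof}

\subsection{Polynomial energy bounds}\label{sub:scaling}

We apply Proposition \ref{prop:deform} a second time, now with $\sigma$ proportional to $s$.

\begin{theo}\label{theo:scaling}
There are constants $A,K\geq1$, depending only on $V$, such that for every unitary module $M$, all $a\in V_d$, all $\phi,\psi\in M$ and all $0<s\leq1$,
\begin{equation}\label{eq:scaling}
|(\phi|Y(a,1)\psi)|\leq A\,(K/s)^d\,\norm a\,\norm\phi_s\norm\psi_s .
\end{equation}
Consequently, $V$ and all its unitary modules are energy-bounded:
\begin{equation}\label{eq:energy}
\norm{a_n\psi}\leq e^2AK^d\norm a\,(1+|n|)^d\,\norm{(1+L_0)^d\psi}.
\end{equation}
\end{theo}

\begin{proof}
The estimate \eqref{eq:scaling} passes to orthogonal sums, so we may assume that $M$ is irreducible. Fix $E\geq0$, and let $A\geq1$ be a constant to be chosen below. For $0<s\leq1$, let $\Lambda(s)$ be the least number $\Lambda\geq1$ such that
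\[
|(\phi|Y(b,1)\psi)|\leq A\Lambda^h\norm b\norm\phi_s\norm\psi_s
\quad\text{for all }h,\ b\in V_h,\ \phi,\psi\in M_{\leq E}.
\]
The condition is automatic for $h=0$. By Proposition \ref{prop:exp}, $\Lambda(s)$ is finite and bounded on $(0,1]$, with a bound that may depend on $E$. We must show that $s\Lambda(s)$ is bounded independently of $E$ and $M$.

Let $a\in V_k$ be a unit vector with $k>0$, let $\psi\in M_{\leq E}$ satisfy $\norm\psi_s\leq1$, and put $q:=e^{-2\eps}$. By unitarity and \eqref{eq:ope},
\begin{align*}
\norm{Y(a,1)\psi}_{-\eps}^2
&=q^k(\psi|Y(\overline a,1)Y(a,q)q^{L_0}\psi)\\
&=\pm q^k\sum_{h\in\Z_{\geq0}}(q-1)^{h-2k}\bigl(\psi\,\big|\,Y(a_{(2k-1-h)}\overline a,1)q^{L_0}\psi\bigr).
\end{align*}
The homogeneous components of $a_{(2k-1-h)}\overline a$ have weight at most $h$. By \eqref{eq:bar} and Proposition \ref{prop:exp}, their norms sum to at most $C^kK_0^{2k+h}$. If $\eps\leq(4K_0\Lambda(s))^{-1}$, then $\eps\leq1-q\leq2\eps$, and so
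\[
\norm{Y(a,1)\psi}_{-\eps}^2\leq A(CK_0^2)^k\eps^{-2k}\sum_{h\geq0}\bigl(2\eps K_0\Lambda(s)\bigr)^h\leq2A(CK_0^2)^k\eps^{-2k}.
\]
For larger $\eps$ we use monotonicity in $\eps$. Hence there is $K_2\geq1$, depending only on $V$ and not on $A$, such that
\[
N_E(k;\eps,s)\leq\sqrt A\,K_2^k\bigl(\Lambda(s)+\eps^{-1}\bigr)^k\qquad(\eps>0).
\]
This also holds trivially for $k=0$.

Choose $t\geq1$ with $C_0K_2e^{-t}\leq1$, and set $A:=e^{2ct}$. For $0<s\leq\frac12$, apply Proposition \ref{prop:deform} with $\sigma:=s/(2t)$ and $\eps=\sigma e^{-t}/4$. For every $d$ we obtain
\begin{align*}
N_E(d;\sigma/2,2s)&\leq e^{ct}\sqrt A\,\Bigl(\frac{C_0K_2}\sigma\bigl(\eps\Lambda(s)+1\bigr)\Bigr)^d\\
&\leq A\Bigl(\frac{\Lambda(s)}4+\frac{2tC_0K_2}s\Bigr)^d .
\end{align*}
Since $\sigma/2\leq2s$, we have $|(\phi|Y(a,1)\psi)|\leq\norm\phi_{2s}\norm{Y(a,1)\psi}_{-\sigma/2}$. It follows that
\[
\Lambda(2s)\leq\frac{\Lambda(s)}4+\frac{2tC_0K_2}s .
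\]
The finite number $\mu:=\sup_{0<s\leq1}s\Lambda(s)$ therefore satisfies $\mu\leq\mu/2+4tC_0K_2$. So $\mu\leq K:=8tC_0K_2$, which proves \eqref{eq:scaling}.

For $\psi\in M_\ell$, take $\phi=a_n\psi$ and $s=(1+\ell+|n|)^{-1}$ in \eqref{eq:scaling}. This gives \eqref{eq:energy} for homogeneous $\psi$. The general case follows because $a_n$ maps different weight spaces into orthogonal ones.
\end{proof}

\begin{rem}
The power $s^{-d}$ in \eqref{eq:scaling} cannot be improved, since $\norm{Y(a,1)\Omega}_{-s}=(2\sinh s)^{-d}\norm a$ for quasi-primary $a\in V_d$. It is this exact power that we use below. We neither claim nor need the mode bounds of order $d-1$ on which \cite{CTW22} and \cite{OAI26} rely.
\end{rem}

\subsection{Local energy bounds and locality}

In this subsection $M$ is any unitary module. We work with a class of fields that also contains the creation operators of Section \ref{sec:reps}.

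\begin{defin}
A \emph{regular primary field} of weight $d\geq0$ on $M$ is a family of linear maps $\Phi_n:M\to M$, indexed by a coset of $\Z$ in $\R$, such that $[L_m,\Phi_n]=((d-1)m-n)\Phi_{m+n}$ and, for some constant $C_\Phi$,
\begin{equation}\label{eq:regular}
\Bigl|\sum_n(\phi|\Phi_n\psi)\Bigr|\leq C_\Phi s^{-d}\norm\phi_s\norm\psi_s
\qquad(\phi,\psi\in M,\ 0<s\leq1).
\end{equation}
\end{defin}

As in the proof of \eqref{eq:energy}, the $\Phi_n$ and their adjoints satisfy polynomial energy bounds. For $g\in C_c^\infty(\R)$, let $\Phi(g)$ be the closure of $\sum_n\widehat g(n)\Phi_n$, where $\widehat g(n)=\frac1{2\pi}\int g(x)e^{-inx}dx$. We say that $g$ is \emph{localized in} $I$ if its support lies in one component of the preimage of $I$ in $\R$. By Theorem \ref{theo:scaling}, each primary vector $a\in V$ defines a regular primary field. The operators $Y(a,f)$ with $\supp f\subset I$ are then the $\Phi(g)$ with $g$ localized in $I$.

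On $\Hil_M^\infty$ we have
\begin{align}
i[T(u),\Phi(g)]&=\Phi\bigl((d-1)u'g-ug'\bigr),\label{eq:infcov}\\
U(\gamma)\Phi(g)U(\gamma)^*&=\Phi(\gamma_*g),\qquad(\gamma_*g)(\gamma(x)):=\gamma'(x)^{d-1}g(x).\label{eq:cov}
\end{align}
The first identity restates the commutation relations. It shows that the derivative in $t$ of $e^{-itT(u)}\Phi((\exp tu)_*g)e^{itT(u)}\psi$ vanishes. This gives the second identity for exponentials, and hence for all $\gamma$; compare \cite[Proposition 6.4]{CKLW18}.

\begin{prop}\label{prop:local}
Let $\Phi$ be a regular primary field, or the field $T$. Let $g$ be localized in $I$.
\begin{itemize}
\item[(i)] There are a real $u\in C^\infty(S^1)$ supported in $I$, an integer $m\geq1$ and constants $r,C_g$ such that
\[
\norm{\Phi(g)\psi}\leq C_g\norm{(T(u)+r)^{2m}\psi}\qquad(\psi\in\Hil_M^\infty).
\]
\item[(ii)] Let $G$ be a closed operator which has $\Hil_M^\infty$ as a core and acts continuously on it. Suppose that, on $\Hil_M^\infty$, $G$ commutes with $\Phi(g)$, with $\Phi(g)^*$, and with all $T(u)$ such that $\supp u\subset I$. Then $W^*(G)$ and $W^*(\Phi(g))$ commute.
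\end{itemize}
\end{prop}

\begin{proof}
(i) Suppose first that $\Phi$ is a regular primary field of weight $d$, and fix an integer $m>d$. For $0<\lambda\leq1$ we have
\[
(1+\lambda L_0)^{-m}=\frac1{(m-1)!}\int_0^\infty y^{m-1}e^{-y}e^{-y\lambda L_0}\,dy .
\]
Use this formula on both sides of the form $\sum_n\Phi_n$, with variables $y_1,y_2$, and apply \eqref{eq:regular} with $s=\lambda\min(y_1,y_2,1)$. The resulting double integral converges because $m>d$. Next, $\Phi(g)$ is the integral of the rotated forms $e^{ixL_0}(\sum_n\Phi_n)e^{-ixL_0}$ against $g(x)/2\pi$. We obtain
\begin{equation}\label{eq:global}
|(\phi|\Phi(g)\psi)|\leq C'\lambda^{-d}\norm g_{L^1}\norm{(1+\lambda L_0)^m\phi}\,\norm{(1+\lambda L_0)^m\psi},
\end{equation}
with $C'$ independent of $\lambda$ and of $g\in C_c^\infty(\R)$. By continuity this holds for all $\phi,\psi\in\Hil_M^\infty$.

Choose $w\in C^\infty(S^1)$ supported in $I$, with $0\leq w\leq1$ and $w=1$ near the image of $\supp g$. For $\eta>0$, put
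\[
u:=w^2,\qquad u_\eta:=\frac{u+\eta}{1+\eta},\qquad
r:=1+\frac c{12\pi}\int_{S^1}w'^2,\qquad Q_\eta:=T(u_\eta)+r .
\]
Let $\lambda\in(0,1]$ and $\gamma$ be associated with $u_\eta$ as in \eqref{eq:straighten}. Then $U(\gamma)Q_\eta U(\gamma)^*=\lambda L_0+\kappa$ for some $\kappa\geq1$. In particular, $Q_\eta\geq1$ and $Q_\eta$ maps $\Hil_M^\infty$ bijectively onto itself.

Since $\gamma'=\lambda$ on $\supp g$, we have $\norm{\gamma_*g}_{L^1}=\lambda^d\norm g_{L^1}$. When we combine \eqref{eq:cov} and \eqref{eq:global}, the powers of $\lambda$ therefore cancel:
\begin{equation}\label{eq:twosided}
\norm{Q_\eta^{-m}\Phi(g)\psi}\leq C'\norm g_{L^1}\norm{Q_\eta^m\psi}.
\end{equation}
The same holds for the derivatives of $g$. By \eqref{eq:infcov} we have $[Q_\eta,\Phi(g)]=i\Phi(g')$, so
\[
\Phi(g)\psi=\sum_{j=0}^m\binom mji^j\,Q_\eta^{-m}\Phi(g^{(j)})Q_\eta^{m-j}\psi .
\]
Hence $\norm{\Phi(g)\psi}\leq C_g\norm{Q_\eta^{2m}\psi}$, with $C_g$ independent of $\eta$. Since $T(u_\eta)=(T(u)+\eta L_0)/(1+\eta)$, we may let $\eta\downarrow0$.

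The field $T$ satisfies \eqref{eq:regular} with $d=2$ by Theorem \ref{theo:scaling}. As $u_\eta$ is constant and $\gamma$ is affine near $\supp g$, the relation $[Q_\eta,T(g)]=iT(g')$ still holds, and \eqref{eq:cov} only acquires the additive scalar $\frac c{24}(1-\lambda^2)\widehat g(0)$. So \eqref{eq:twosided} holds with a larger $C'$, and the rest is unchanged.

(ii) Take $u$ as in (i), and a real even $\omega\in C_c^\infty(\R)$ with integral $1$. Put
\[
F_n:=\int_\R\omega(t)e^{itT(u)/n}\,dt .
\]
These operators are bounded and self-adjoint, and they preserve $\Hil_M^\infty$. They converge pointwise to the identity both on $\Hil_M$ and on $\Hil_M^\infty$. Each $F_n$ is a Schwartz function of $T(u)$, so by (i) the operator $\Phi(g)F_n$ is bounded on $\Hil_M^\infty$ in the Hilbert norm. Since $\Phi(g)$ is closed, $F_n$ maps $\Hil_M$ into its domain, and $B_n:=\Phi(g)F_n$ is bounded and everywhere defined. On $\Hil_M^\infty$ we have $B_n^*=F_n\Phi(g)^*$.

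Differentiating $e^{-itT(u)}Ge^{itT(u)}\psi$ shows that $G$ commutes with $e^{itT(u)}$ on $\Hil_M^\infty$. Thus $F_n$, $B_n$ and $B_n^*$ preserve a core of $G$ and commute with $G$ there. It follows that they belong to $W^*(G)'$. For $x\in W^*(G)$ and $\psi\in\Hil_M^\infty$ we get
\[
F_nx\psi\to x\psi,\qquad\Phi(g)F_nx\psi=B_nx\psi=xB_n\psi\to x\Phi(g)\psi .
\]
As $\Phi(g)$ is closed and has $\Hil_M^\infty$ as a core, $x\Phi(g)\subseteq\Phi(g)x$. The same is true for $x^*$, which proves (ii).
\end{proof}

\begin{theo}\label{theo:main}
Every simple unitary VOSA $V$ is strongly graded-local. In particular, $\A_V$ is an irreducible graded-local conformal net.
\end{theo}

\begin{proof}
By Theorem \ref{theo:scaling}, $V$ is energy-bounded. As a unitary Virasoro module, $V$ is a direct sum of lowest weight modules. So it is generated by the set $\mathfrak F$ consisting of $\nu$ and all primary vectors.

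Let $a\in\mathfrak F$, let $b\in V$ have definite parity, and let $f_1,f_2$ be test functions supported in $I'$ and $I$ respectively. The operator $G:=ZY(b,f_2)Z^*$ equals $Y(b,f_2)$ if $b$ is even, and $\pm iY(b,f_2)\Gamma$ if $b$ is odd. On $\Hil_V^\infty$ it therefore commutes, in the ordinary sense, with every smeared vertex operator supported in $I'$. By Proposition \ref{prop:local}(ii), applied to the interval $I'$, the algebras $W^*(G)$ and $W^*(Y(a,f_1))$ commute. Hence $\A_{\mathfrak F}(I')\subseteq Z\A_V(I)'Z^*\subseteq Z\A_{\mathfrak F}(I)'Z^*$, and Theorem \ref{theo:generators} applies.
\end{proof}

Henriques and Tener proved that $V\mapsto\A_V$ is a bijection, on isomorphism classes, from strongly local simple unitary VOAs to irreducible local conformal nets; see \cite{HT25,HT26a} and \cite[Section 1 and Theorem 5.11]{HT26b}. Theorem \ref{theo:main} removes the restriction on $V$.

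\begin{cor}
The map $V\mapsto\A_V$ is a bijection between isomorphism classes of simple unitary VOAs and of irreducible local conformal nets.
\end{cor}

\begin{rem}
For simply laced $\g$, the simple principal $W$-algebra of central charge $c$ is unitary for every $c\geq\operatorname{rank}\g$ by \cite{KMP26}. By Theorem \ref{theo:main}, all members of these continuous families generate conformal nets.
\end{rem}

\section{Representation theory}\label{sec:reps}

A \emph{representation} of $\A_V$ is a family of normal representations $\pi_I$ of the algebras $\A_V(I)$ on one Hilbert space, compatible with inclusions of intervals. A unitary module $M$ is \emph{strongly integrable} if $\A_V$ has a representation $\pi^M$ on $\Hil_M$ with $\pi^M_I(Y(a,f))=Y^M(a,f)$ whenever $\supp f\subset I$. Here $Y^M(a,f)$ is the smeared vertex operator on $\Hil_M$, and $\pi_I^M$ acts on affiliated closed operators through their polar decompositions. This notion is due to Carpi, Weiner and Xu; see \cite[Section 4]{Gui19}.

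\subsection{Integration of unitary modules}

Let $M$ be an irreducible unitary module with lowest weight $\Delta$, and fix a unit vector $\psi_0\in M_\Delta$. The associated \emph{creation operator} is
\[
\Y(z)b:=e^{zL_{-1}}Y(b,-z)\psi_0=\sum_{n\in\Z}\Y_nb\,z^{-n}\qquad(b\in V),
\]
so that $\Y_nV_k\subseteq M_{\Delta+k-n}$. It has the following standard properties, see \cite[Section 5.4]{FHL93}:
\begin{gather}
[L_m,\Y(z)]=\bigl(z^{m+1}\partial_z+(m+1)\Delta z^m\bigr)\Y(z),\label{eq:Yprimary}\\
(x-z)^N\bigl(Y(a,x)\Y(z)-\Y(z)Y(a,x)\bigr)=0,\label{eq:Ylocal}
\end{gather}
where $N$ depends on $a$. The second identity is a restatement of weak associativity on $\psi_0$, so no sign appears for odd $a$.

Put $\Y^\dagger(z):=\sum_n\Y_n^*z^{n-2\Delta}$, where $\Y_n^*:M\to V$ is the adjoint of $\Y_n$. Taking adjoints shows that $\Y^\dagger$ also satisfies a relation of the form \eqref{eq:Ylocal}, and that $[L_{-1},\Y^\dagger(z)]=\partial_z\Y^\dagger(z)$. For $h\in\Z_{\geq0}$, let $v_h:=\Y_h^*\psi_0\in V_h$. Since $L_1\psi_0=0$, we have $(v_h|b)=(-1)^h(\psi_0|b_0\psi_0)$ for $b\in V_h$. Proposition \ref{prop:exp} then gives
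\begin{equation}\label{eq:vh}
\norm{v_h}\leq K_0^{h+2\Delta}.
\end{equation}

The next lemma is the fusion relation of creation and annihilation operators, familiar in the rational setting \cite{Gui19,Ten24}. We give a proof that does not use rationality.

\begin{lem}\label{lem:fusion}
Let $b,b'\in V$ and $K_0/(K_0+1)<q<1$. Then
\[
(b'|\Y^\dagger(1)\Y(q)b)=\sum_{h\geq0}(1-q)^{h-2\Delta}(b'|Y(v_h,q)b),
\]
and both sides converge.
\end{lem}

\begin{proof}
We may take $b,b'$ homogeneous. Consider $\Xi(w):=(1-w)^{2\Delta}\Y^\dagger(1)\Y(w)$, whose matrix elements are formal Laurent series in $w$. Since $\Y(w)\Omega=e^{wL_{-1}}\psi_0$, translation covariance gives
\begin{equation}\label{eq:Xivac}
\Xi(w)\Omega=\sum_{h\geq0}(1-w)^he^{wL_{-1}}v_h .
\end{equation}
Each homogeneous component of the right side is a polynomial in $w$. Hence
\begin{align*}
f_+(x,w)&:=(b'|Y(b,x)\Xi(w)\Omega)\in\C[w]((x^{-1})),\\
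f_-(x,w)&:=(b'|\Xi(w)Y(b,x)\Omega)\in\C((w))[[x]].
\end{align*}
By the locality of $\Y$ and $\Y^\dagger$, these series agree after multiplication by $(x-1)^N(x-w)^N$ for large $N$. The common product lies in both spaces, so it is a polynomial $p(x,w)$. Setting $x=0$ in $f_-$ gives $(b'|\Xi(w)b)=w^{-N}p(0,w)$. Thus the left side in the lemma converges to $(1-q)^{-2\Delta}q^{-N}p(0,q)$.

Now put $f_h(x):=(e^{qL_1}b'|Y(b,x-q)v_h)$, which is a Laurent polynomial in $x-q$. By \eqref{eq:Xivac}, $f_+(x,q)$ is the sum over $h$ of the expansions of $(1-q)^hf_h(x)$ at $x=\infty$. This sum is finite in each power of $x$. Re-expanding at infinity in powers of $x-q$, we see that $\sum_h(1-q)^hf_h(x)$ is the Laurent series in $x-q$ of
\[
\frac{p(x,q)}{(x-1)^N(x-q)^N}
\]
on the region $|x-q|>1-q$.

This argument applies to every vector $b'$. Apply it with $e^{qL_1}b'$ replaced in turn by each of its finitely many homogeneous components. For such a component, $f_h$ is a monomial in $x-q$, and different $h$ give different exponents. So the sum over $h$ is itself a Laurent series and converges on $|x-q|>1-q$. Adding the components, the same is true of the original sum. The region contains $x=0$, because $q>\frac12$. Finally, skew-symmetry gives $f_h(0)=(b'|Y(v_h,q)b)$, since $v_h$ is even. Evaluation at $x=0$ proves the lemma.
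\end{proof}

\begin{theo}\label{theo:modules}
Every unitary module $M$ of a simple unitary VOSA is strongly integrable. If $M$ is irreducible, then so is $\pi^M$. Non-isomorphic irreducible modules give inequivalent representations.
\end{theo}

\begin{proof}
By taking direct sums, it is enough to treat irreducible $M$. Let $0<s\leq1$ and $q:=e^{-2\delta s}$, where $\delta\in(0,1]$ is a small constant. Lemma \ref{lem:fusion} and the identity $Y(v_h,q)q^{L_0}=q^{-h}q^{L_0}Y(v_h,1)$ give, for $b\in V$,
\begin{align*}
\norm{\Y(1)b}_{-\delta s}^2&=q^\Delta(b|\Y^\dagger(1)\Y(q)q^{L_0}b)\\
&=\sum_{h\geq0}q^{\Delta-h}(1-q)^{h-2\Delta}(q^{L_0}b|Y(v_h,1)b).
\end{align*}
By Theorem \ref{theo:scaling} and \eqref{eq:vh}, this is at most
\[
A\Bigl(\frac{K_0}{1-q}\Bigr)^{2\Delta}\norm b_s^2\sum_{h\geq0}\Bigl(\frac{(1-q)KK_0}{qs}\Bigr)^h .
\]
For $\delta$ small enough, independently of $s$, the last sum is at most $2$ and $1-q\geq\delta s$. Hence $\norm{\Y(1)b}_{-s}\leq C_Ms^{-\Delta}\norm b_s$ for some constant $C_M$. Define $\Phi_{n-\Delta}$ on $V\oplus M$ to be $\Y_n$ on $V$ and $0$ on $M$. By this estimate and \eqref{eq:Yprimary}, $\Phi$ is a regular primary field of weight $\Delta$.

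Let $\mathcal N(I)$ be the von Neumann algebra on $\Hil_V\oplus\Hil_M$ generated by the closed operators $Y(a,f)\oplus Y^M(a,f)$ with $\supp f\subset I$. Its elements have the form $x=x_V\oplus x_M$, and $x\mapsto x_V$ is a normal $*$-homomorphism onto $\A_V(I)$. We show that it is injective.

Let $g$ be localized in $I'$. By the locality of $\Y$ and $\Y^\dagger$, the generators of $\mathcal N(I)$ commute with $\Phi(g)$ and $\Phi(g)^*$ on smooth vectors. They also commute there with $T(u)$ for $\supp u\subset I'$. Proposition \ref{prop:local}(ii) gives $x\Phi(g)\subseteq\Phi(g)x$ for all $x\in\mathcal N(I)$. So if $x_V=0$, then $x_M\Phi(g)b=0$ for all $b\in V$.

For $\xi\in\Hil_M$, the tempered distribution $g\mapsto(\xi|x_M\Phi(g)b)$ on $\R$ has spectrum in a half-line. It vanishes on an interval, so it vanishes identically. Hence $x_M\Y_nb=0$ for all $n$ and $b$. The span of the vectors $\Y_nb$ is invariant under $L_{-1}$ by \eqref{eq:Yprimary}, so it contains the coefficients of $Y(b,-z)\psi_0=e^{-zL_{-1}}\Y(z)b$. These span a non-zero submodule, cf.\ \cite[Proposition 4.5.6]{LL04}, and thus all of $M$. Therefore $x_M=0$.

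We can now define a normal representation of $\A_V(I)$ by $\pi_I^M(x_V):=x_M$. These maps are compatible with inclusions because $\mathcal N$ is isotonous. Polar decompositions respect direct sums, so $\pi_I^M(Y(a,f))=Y^M(a,f)$.

Finally, let a bounded operator $y$ intertwine $\pi^M$ and $\pi^{M'}$. Then $yY^M(a,f)\subseteq Y^{M'}(a,f)y$ whenever $f$ is supported in an interval. A partition of unity gives $(\overline a_{-n}\phi|y\psi)=(\phi|ya_n\psi)$ for all $\psi\in M$ and $\phi\in M'$. The case $a_n=L_0$ shows that $yM_\ell\subseteq M'_\ell$. So $y$ restricts to a module homomorphism, and the remaining statements follow from Schur's lemma.
\end{proof}

\begin{cor}\label{cor:finite}
If $\A_V$ is completely rational, then the lowest weights of the irreducible unitary $V$-modules form a finite set.
\end{cor}

\begin{proof}
The Bose subnet of $\A_V$ is completely rational \cite[Remark 4.4]{CG}, and it is the net of the even part $V_{\overline0}$ \cite[Section 6]{CGH}. It has finitely many classes of irreducible representations \cite{KLM01}. By Theorem \ref{theo:modules}, $V_{\overline0}$ has finitely many classes of irreducible unitary modules. The lowest weight of a unitary $V$-module is the lowest weight of one of its irreducible $V_{\overline0}$-summands.
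\end{proof}

\subsection{\texorpdfstring{Minimal $W$-algebra nets}{Minimal W-algebra nets}}

Let $W_k(\g,f)$ be a unitary minimal $W$-algebra. Carpi and Gaudio \cite[Theorem 4.10]{CG} showed that its net is completely rational if $W_k(\g,f)$ is strongly rational. They proved the converse for collapsing levels $k$, and for $\g=\mathfrak{sl}_2$, $\mathfrak{psl}(2|2)$ and $\mathfrak{spo}(2|m)$ with $1\leq m\leq3$. We now cover the remaining cases.

\begin{theo}\label{theo:W}
The net of a unitary minimal $W$-algebra $W_k(\g,f)$ is completely rational if and only if $W_k(\g,f)$ is strongly rational.
\end{theo}

\begin{proof}
By the results just quoted, it suffices to show that the net is not completely rational when $k$ is non-collapsing and $\g\neq\mathfrak{sl}_2,\mathfrak{spo}(2|1),\mathfrak{spo}(2|2)$. All such pairs $(\g,k)$ appear in \cite[Table 1]{AKMP24}.

Let $\g^\natural$ be the centralizer of the minimal $\mathfrak{sl}_2$-triple, and let $m_i$ be the levels of the affine subalgebras attached to its simple summands. By that table, the $m_i$ are non-negative integers. The level $k$ is collapsing if some $m_i$ vanishes, and also if $\g=\mathfrak{spo}(2|3)$ and $m_1=1$; see \cite[Remark 3.4]{CG}. Hence $m_i+\chi_i\geq0$ for all $i$, where $\chi_i=-2$ for $\mathfrak{spo}(2|3)$ and $\chi_i=-1$ otherwise.

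Under this condition, the irreducible highest weight module $L^W(0,\ell)$ of the universal minimal $W$-algebra, with trivial $\g^\natural$-weight and lowest energy $\ell$, is unitary for every $\ell\geq0$. This is proved in \cite{KMP23}; see \cite[Theorem 2.3]{AKMP24}. By \cite[Section 5]{AKMP24}, these modules descend to the simple quotient $W_k(\g,f)$. So every $\ell\geq0$ is the lowest weight of an irreducible unitary $W_k(\g,f)$-module. By Corollary \ref{cor:finite}, the net is not completely rational.
\end{proof}

\end{document}
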